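# The $p$-adic Furstenberg set theorem via Mann's $\alpha+\beta$ theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof that every $(s,t)$-Furstenberg set in $\mathbb Q_p^2$ has Hausdorff dimension at least $\min\{s+t,\frac{3s+t}{2},s+1\}$. An entropy inequality reduces the problem to bounding the sum of two sets of digit positions, and Mann's theorem on Schnirelmann density gives the sharp exponent. No projection theorem, sum-product theorem or Fourier analysis is used.

## 1. Introduction

Fix a prime $p$. A set $E\subset\mathbb Q_p^2$ is an *$(s,t)$-Furstenberg set* if there is a family $\mathcal L$ of lines with $\dim_H\mathcal L\ge t$ such that $\dim_H(E\cap\ell)\ge s$ for all $\ell\in\mathcal L$. Here $\dim_H\mathcal L$ is the larger of the dimensions of $\mathcal L$ in the charts $y=ux+v$ and $x=uy+v$. Put
$$\varphi(s,t)=\min\Big\{t,\frac{s+t}{2},1\Big\}.$$

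**Theorem 1** (Shen [S, Theorem 1.1]). *Let $s\in(0,1]$ and $t\in(0,2]$. Every $(s,t)$-Furstenberg set $E\subset\mathbb Q_p^2$ satisfies*
$$\dim_HE\ge s+\varphi(s,t)=\min\Big\{s+t,\frac{3s+t}{2},s+1\Big\},$$
*and this bound is attained.*

We deduce the lower bound from a finite statement. A *flag* modulo $p^n$ is a triple $(x,u,v)\in(\mathbb Z/p^n)^3$. It encodes the line $\ell=(u,v)$ and the point $P=(x,ux+v)$ on that line. The flag is determined by $(\ell,x)$, and also by $(P,u)$.

**Theorem 2.** *Given $s\in(0,1]$, $t\in(0,2]$ and $\kappa>0$, there is $\theta>0$ such that the following holds for all large $n$. Suppose that a random flag modulo $p^n$ and a number $W$ satisfy, for $0\le k\le n$:*

1. *each value of $\ell \bmod p^k$ has probability at most $p^{\theta n-tk}$;*
2. *given $\ell$, each value of $x\bmod p^k$ has probability at most $p^{\theta n-sk}$;*
3. *given $\ell$, each value of $x$ has probability at most $1/W$.*

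*Then $P$ takes at least $Wp^{(\varphi(s,t)-\kappa)n}$ values.*

For uniform distributions, this is the discretized theorem [S, Theorem 6.1] with points and lines interchanged.

### Previous work

Over $\mathbb R$, the sharp bound is due to Orponen and Shmerkin [OS1] for regular configurations and to Ren and Wang [RW] in general. Over $\mathbb Q_p$, Ren and Shen [RS] treated the ranges $t\le s$ and $t\ge2-s$, and the semi-well-spaced case. Shen [S] then proved Theorem 1, and his is the only earlier proof that I know.

Shen's proof follows the Euclidean route. It starts from a $p$-adic Bourgain projection theorem [OR]. It derives in turn a thin-tube estimate, an $ABC$ sum-product theorem (using Balog–Szemerédi–Gowers and Plünnecke–Ruzsa), a projection theorem for regular sets, and the regular case of Theorem 2. A multiscale decomposition then combines this case with the high-low estimate of [RS].

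The polynomial method has recently given the analogous theorem over prime fields [L, MX]. Those results concern exact incidences over a field and do not cover $\mathbb Z/p^n$.

### What is new

The contribution of this paper is the proof. It replaces the whole chain above by four elementary lemmas, all proved here, and it treats all $(s,t)$ at once. Apart from basic facts about Hausdorff dimension, we assume only the standard properties of entropy and relative entropy, including Pinsker's inequality [CT].

Here is the idea, informally. Let $S$ be the set of digit positions at which $x$ is still random given $\ell$ and its earlier digits. Let $T$ be the corresponding set for the slope $u$ given $P$. For most pairs $(i,j)\in S\times T$, the product $ux$ forces a digit of the intercept near position $i+j$ to be uniformly distributed (Lemma 5). Each such position contributes a full digit to the mutual information of $P$ and $\ell$ (Lemma 4). If $S$ and $T$ have densities $s$ and $\sigma$, Mann's theorem (Lemma 3) shows that these positions have density at least $\min\{1,s+\sigma\}$. Where $T$ has density below $\sigma$, the point determines most of the line, and we gain $t-\sigma$ instead. Balancing the two gains gives $(s+t)/2$.

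Several ingredients have precedents.

- Mann's theorem was applied to sets of $p$-adic scales by Salehi Golsefidy [SG], to prove a non-sharp sum-product estimate.
- The principle that branching of one summand forces uniformity of the other underlies Hochman's inverse theorem [H]. Such inverse theorems are applied to related problems in [O, OS2].
- Cohen, Pohoata and Zakharov [CPZ] study point-line pairs through multi-parameter branching functions of rectangles.
- Lemma 6 is a variant of Bourgain's uniformization of trees [B].

## 2. Mann's theorem

We include Dyson's proof [D] of Mann's theorem [M]. Write $A(k)=|A\cap[1,k]|$.

**Lemma 3.** *Let $A,B$ be finite sets of nonnegative integers, and let $n\ge0$ be an integer.*

*(a) If $0\in A\cap B$, $0<\lambda\le1$, and $A(k)+B(k)\ge\lambda k$ for $k=0,\dots,n$, then $(A+B)(n)\ge\lambda n$.*

*(b) If $s,\sigma>0$, and $|A\cap[0,k)|\ge sk$ and $|B\cap[0,k)|\ge\sigma k$ for $k=0,\dots,n$, then*
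$$|(A+B+\{0,1\})\cap[0,n)|\ge\min\{1,s+\sigma\}\,n.$$

*Proof.* (a) We induct on $n$, and for fixed $n$ on $|B|$. The cases $n=0$ and $B=\{0\}$ are trivial. Otherwise let $e$ be the least element of $A$ with $e+B\not\subset A$; the largest element of $A$ has this property. Put
$$A'=A\cup(e+B),\qquad B'=\{b\in B:e+b\in A\}.$$
Then $0\in B'\subsetneq B$ and $A'+B'\subset A+B$. It therefore suffices to check that $A'(k)+B'(k)\ge\lambda k$ for $k\le n$.

Each $b\in B\setminus B'$ gives an element $e+b$ of $A'\setminus A$, so
$$A'(k)+B'(k)\ge A(k)+|B\cap[1,k-e]|.$$
If no element of $B\cap[1,k]$ exceeds $k-e$, we are done. Otherwise let $b$ be the least such element and put $r=k-b$. Then $0\le r<\min\{e,n\}$, and the right side above equals $A(k)+B(b-1)$.

By the minimality of $e$, we have $a+B\subset A$ for all $a\in A\cap[0,r]$. This gives $A(k)-A(b-1)\ge1+A(r)$. It also gives $A(r)=(A+B)(r)$, which is at least $\lambda r$ by induction. Hence
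$$A(k)+B(b-1)\ge A(b-1)+B(b-1)+1+\lambda r\ge\lambda(b-1)+1+\lambda r\ge\lambda k.$$

(b) We may assume $n\ge1$, so that $0\in A\cap B$. Apply (a) to $\{0\}\cup(A+1)$ and $\{0\}\cup(B+1)$. The positive elements of their sum lie in $A+B+\{1,2\}$. ∎

## 3. An entropy inequality for rectangles

Let $q$ be a power of $p$, and consider any random flag modulo $q^N$. Entropy $H$ and mutual information $I$ are taken to base $q$. For $w\in\mathbb Z/q^N$ and $k\le N$, let $w_k\in\{0,\dots,q^k-1\}$ be the residue of $w$ modulo $q^k$. Write $\ell_k=(u_k,v_k)$.

For $i,j\ge0$ with $i+j\le N$, define
$$R_{i,j}=\big(x_i,\ u_j,\ (v+ux_i)_{i+j}\big).$$
Geometrically, this is the $q^{-i}\times q^{-i-j}$ rectangle that contains $P$ and points along $\ell$. In particular $R_{0,j}=\ell_j$. For $i\le i'\le N$ we have
$$v+ux_{i'}\equiv v+ux_i+u_j(x_{i'}-x_i)\pmod{q^{i+j}}.$$
This congruence gives three facts.

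- **(R1)** $R_{i,j}$ is determined by $(\ell,x_i)$, and also by $(P,u_j)$.
- **(R2)** $R_{i,j}$ is determined by $R_{i+1,j}$, and also by $R_{i,j+1}$.
- **(R3)** $(R_{i,j+1},x_{i+1})$ and $(R_{i+1,j},u_{j+1})$ determine each other.

For $i+j<N$, put
$$\alpha_{i,j}=H(R_{i,j+1}\mid R_{i,j},u_{j+1}).$$
This is the conditional entropy of the digit of $v+ux_i$ in position $i+j$. The next lemma lets us collect one such term from each antidiagonal $i+j=k$, with no relation required between the choices.

**Lemma 4.** *Fix $0\le j_0\le N$, and let $A_k=\max\{\alpha_{i,j}:i+j=k,\ j\ge j_0\}$. Then*
$$H(P)\ge H(x\mid\ell)+H(\ell_{j_0})-H(u_{j_0}\mid P)+\sum_{k=j_0}^{N-1}A_k.$$

*Proof.* Let $\beta_{i,j}=H(x_{i+1}\mid R_{i,j})$ and $\gamma_{i,j}=H(u_{j+1}\mid R_{i,j})$. By (R2), $\beta_{i,j}$ is nonincreasing in $j$ and $\gamma_{i,j}$ is nonincreasing in $i$. For $j\ge j_0$ and $k=i+j\le N$, define
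$$J(i,j)=H(R_{i,j})-\sum_{0\le a<i}\beta_{a,k-a}-\sum_{j_0\le b<j}\gamma_{k-b,b}.$$
By (R3),
$$J(i+1,j)-J(i,j+1)=\big(H(R_{i+1,j})+\gamma_{i+1,j}\big)-\big(H(R_{i,j+1})+\beta_{i,j+1}\big)=0.$$
So $J(i,j)$ depends only on $k=i+j$, and we call it $J_k$. Comparing $J(i,j+1)$ with $J(i,j)$ term by term, and using the monotonicity of $\beta$ and $\gamma$, we get
$$J_{k+1}-J_k\ge H(R_{i,j+1})-H(R_{i,j})-\gamma_{i,j}=\alpha_{i,j}.$$
Thus $J_{k+1}-J_k\ge A_k$.

Finally we evaluate $J$ at $i=0$. We have $J_{j_0}=H(\ell_{j_0})$. By (R1), $\gamma_{N-b,b}\ge H(u_{b+1}\mid P,u_b)$, so
$$J_N\le H(\ell)-H(u\mid P)+H(u_{j_0}\mid P)=H(P)-H(x\mid\ell)+H(u_{j_0}\mid P).$$
The equality holds because $H(\ell,x)=H(P,u)$. Summing the increments of $J$ proves the lemma. ∎

## 4. Two random digits force a uniform digit

For a random variable $X$, define
$$\operatorname{bias}(X)=\max\big\{0,\ 2\max_c\mathbb P(X=c)-1\big\}.$$
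This equals $1$ when $X$ is constant. Let $\operatorname{bias}(X\mid Y)$ be the average bias of the conditional laws of $X$ given $Y$. Bias is a convex function of the law, so conditioning on more information can only increase it. In the setting of Section 3, put
$$d_i=\operatorname{bias}(x_{i+1}\mid\ell,x_i),\qquad e_j=\operatorname{bias}(u_{j+1}\mid P,u_j).$$

**Lemma 5.** *For each $\varepsilon\in(0,1)$ there is $K=K(q,\varepsilon)\ge1$ with the following property. For every $N$ and every random flag modulo $q^N$, there are numbers $\Delta_{i,j}\ge0$ with $\sum_{i,j}\Delta_{i,j}\le18N$ such that*
$$\alpha_{i,j+2}\ge1-\varepsilon-d_i-e_j-K\Delta_{i,j}\qquad\text{whenever } i+j+3\le N.$$

*Proof.* **A finite model.** For random variables $\xi,\eta,V$ in $\mathbb Z/q^3$, set
$$\Phi=H(V\mid\eta,\ V\bmod q^2)+\operatorname{bias}(\xi\bmod q)+\operatorname{bias}(\eta\bmod q),$$
$$\Delta=I\big(\xi;(\eta,V)\big)+I\big(\eta;(\xi,V+\xi\eta)\big).$$
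We claim that $\Delta=0$ implies $\Phi\ge1$. This is clear if $\xi$ or $\eta$ is constant modulo $q$, so assume that neither is.

Let $\pi_b$ be the law of $V$ given $\eta=b$. Since $\xi$ is independent of $(\eta,V)$, every pair $(a,b)$ of values of $\xi$ and $\eta$ occurs, and the law of $V+\xi\eta$ given this pair is the translate $\pi_b+ab$. Since $\eta$ is independent of $(\xi,V+\xi\eta)$, this law does not depend on $b$. So for all values $a,a'$ of $\xi$ and $b,b'$ of $\eta$,
$$\pi_b+a(b-b')=\pi_{b'}=\pi_b+a'(b-b').$$
Hence $\pi_b$ is invariant under translation by $(a-a')(b-b')$.

Given $b$, choose $b'\not\equiv b$ and $a'\not\equiv a$ modulo $q$. Then $(a-a')(b-b')$ is not divisible by $q^2$. The subgroup that it generates in the cyclic $p$-group $\mathbb Z/q^3$ therefore contains $q^2$. Thus the last base-$q$ digit of $V$ is uniform given $\eta$ and the first two digits. This proves the claim.

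Both $\Phi$ and $\Delta$ are nonnegative continuous functions of the joint law of $(\xi,\eta,V)$. On the compact set $\{\Phi\le1-\varepsilon\}$, the claim gives $\Delta\ge1/K$ for some $K\ge1$. So for every joint law,
$$\Phi\ge1-\varepsilon-K\Delta.\tag{1}$$

**Applying the model inside a rectangle.** Condition on $R_{i,j}=(x_i,u_j,z)$, and define $\xi,\eta,V$ by
$$x_{i+3}=x_i+q^i\xi,\qquad u_{j+3}=u_j+q^j\eta,\qquad(v+ux_i)_{i+j+3}=z+q^{i+j}V.$$
Then $R_{i,j+3}$ carries the same information as $(\eta,V)$. Also $R_{i+3,j}$ carries the same information as $(\xi,\ V+\xi\eta\bmod q^3)$, because
$$v+ux_{i+3}\equiv z+q^iu_j\xi+q^{i+j}(V+\xi\eta)\pmod{q^{i+j+3}}.$$
Now average (1) over the values of $R_{i,j}$. The entropy term becomes $\alpha_{i,j+2}$. By (R1), the two bias terms become at most $d_i$ and $e_j$. The average of $\Delta$ is
$$\Delta_{i,j}:=I(x_{i+3};R_{i,j+3}\mid R_{i,j})+I(u_{j+3};R_{i+3,j}\mid R_{i,j}).$$

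By (R2), the first summand equals $H(x_{i+3}\mid R_{i,j})-H(x_{i+3}\mid R_{i,j+3})$. These entropies lie in $[0,3]$, so for fixed $i$ the sum over $j$ telescopes to at most $9$. Likewise, for fixed $j$ the second summand sums over $i$ to at most $9$. Hence $\sum\Delta_{i,j}\le18N$. ∎

The cyclicity of $\mathbb Z/q^3$ is the only point at which the proof distinguishes $\mathbb Q_p$ from other non-archimedean local fields, over which Theorem 1 fails [S, §1.3].

## 5. Fixing the positions of the random digits

We now condition on a large event so that the random digits of $x$ and $u$ occupy long blocks of positions, fixed in advance. Once the block length $m$ is chosen, write $\Lambda_a=\{am,\dots,(a+1)m-1\}$.

**Lemma 6.** *For every $\varepsilon\in(0,1)$ and every function $\Psi:\mathbb N\to\mathbb R$, there is an integer $D\ge1$ such that the following holds for all large multiples $n$ of $D$. Let $\mu$ be a probability law on flags modulo $p^n$. Then there exist:*

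- *a factorization $n=rmM$ with $m\ge\Psi(q)$, where $q=p^r$ and $N=mM$;*
- *an event $G$ with $\mu(G)\ge q^{-\varepsilon N}$;*
- *sets $S,T\subset\{0,\dots,M-1\}$;*

*such that, under the law $\nu=\mu(\,\cdot\mid G)$ and in base $q$,*
$$H(x_{am}\mid\ell)\le m|S\cap[0,a)|+2\varepsilon N,\qquad H(u_{bm}\mid P)\le m|T\cap[0,b)|+2\varepsilon N\tag{2}$$
*for $0\le a,b\le M$, and*
$$\sum_{i\in\Lambda_a}d_i\le\varepsilon^2m\quad(a\in S),\qquad\sum_{j\in\Lambda_b}e_j\le\varepsilon^2m\quad(b\in T).\tag{3}$$

*Proof.* **Choosing the scales and the event.** Let $L=\lceil2\varepsilon^{-3}\rceil$. Define $r_0=1$ and $r_{h+1}=m_hr_h$, where $m_h$ is an integer with $m_h\ge\max\{\Psi(p^{r_h}),4\varepsilon^{-6}\}$. Put $D=r_L$.

Consider a flag in the support of $\mu$. For $0\le h\le L$, cut the base-$p$ expansion of $x$ into consecutive words of length $r_h$, starting with the least significant digit. Call a word *surprising* if its conditional $\mu$-probability, given $\ell$ and the earlier words, is at most $1/2$. Do the same for $u$, conditioning on $P$ instead of $\ell$. Let $f_h\in[0,2]$ be the proportion of surprising words in $x$ plus the proportion in $u$.

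Conditional probabilities multiply, so a word that contains a shorter surprising word is itself surprising. Hence $f_0\le\dots\le f_L$, and every flag has some $h<L$ with
$$f_{h+1}-f_h\le\varepsilon^3.\tag{4}$$
Fix $h$ for which (4) has probability at least $1/L$, and put $r=r_h$ and $m=m_h$. The words of length $r_h$ are now the $N$ base-$q$ digits. The words of length $r_{h+1}$ are the $M$ blocks of $m$ such digits.

By pigeonholing, there are $S_0,T_0\subset\{0,\dots,M-1\}$ and an event $G$ with $\mu(G)\ge4^{-M}/L$, on which (4) holds and the surprising blocks of $x$ and $u$ are exactly those indexed by $S_0$ and $T_0$. For large $n$,
$$\ln(1/\mu(G))\le2M\le\varepsilon N\ln q.$$
We finish the argument for $x$; the argument for $u$ is identical.

**Bounding the bias.** Let $\mu_i$ and $\nu_i$ be the conditional laws, under $\mu$ and $\nu$, of the base-$q$ digit of $x$ in position $i$, given $(\ell,x_i)$. Then
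$$\operatorname{bias}(\nu_i)\le\nu_i\{c:\mu_i(c)>1/2\}+\|\nu_i-\mu_i\|_1.\tag{5}$$
Indeed, if $\mu_i(c)>1/2$, use $2\nu_i(c)-1\le\nu_i(c)$. Otherwise use $2\nu_i(c)-1\le2(\nu_i(c)-\mu_i(c))\le\|\nu_i-\mu_i\|_1$.

Take $\nu$-expectations in (5) and sum over $i\in\bigcup_{a\in S_0}\Lambda_a$. The first term on the right counts unsurprising digits inside surprising blocks, so by (4) it contributes at most $\varepsilon^3N$. For the second term, Pinsker's inequality and the chain rule for relative entropy (with natural logarithms) give
$$\sum_{i<N}\mathbb E_\nu\|\nu_i-\mu_i\|_1^2\le2\sum_{i<N}\mathbb E_\nu\mathrm{KL}(\nu_i\|\mu_i)\le2\,\mathrm{KL}(\nu\|\mu)=2\ln\frac1{\mu(G)}\le4M.$$
By Cauchy–Schwarz, this term contributes at most $2\sqrt{MN}=2N/\sqrt m\le\varepsilon^3N$. Therefore
$$\sum_{a\in S_0}\sum_{i\in\Lambda_a}d_i\le2\varepsilon^3N.$$
Let $S$ consist of those $a\in S_0$ that satisfy the inequality in (3). Then $|S_0\setminus S|\le2\varepsilon M$.

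**Bounding the entropy.** On $G$, a block with index outside $S_0$ is determined by $\ell$ and the earlier blocks, since at most one value has conditional $\mu$-probability above $1/2$. Every other block has entropy at most $m$. Thus $H(x_{am}\mid\ell)\le m|S_0\cap[0,a)|$, which gives (2). ∎

## 6. Proof of Theorem 2

**Parameters.** Write $\varphi=\varphi(s,t)$. We may assume $\kappa<\varphi$. Choose $s'\in(0,s)$ close to $s$, and $\sigma>0$ close to $\max\{0,(t-s)/2\}$, so that
$$\min\{t-\sigma,\lambda\}\ge\varphi-\kappa/3,\qquad\text{where }\lambda=\min\{1,s'+\sigma\}.$$
Choose $\varepsilon\in(0,1/3)$ with $\big(12+\frac4{s-s'}\big)\varepsilon\le\kappa/3$. Let $D$ be given by Lemma 6 for $\Psi(q)=18K(q,\varepsilon)/\varepsilon^2$.

It suffices to show that, when $D\mid n$ and the hypotheses hold with $\theta=\varepsilon$, the point $P$ takes at least $Wp^{(\varphi-2\kappa/3)n}$ values. For general $n$, pad $x,u,v$ with zero digits up to the next multiple of $D$. This leaves $W$ unchanged. It costs a factor of at most $p^{2D}$ in hypotheses 1 and 2 and in the number of values of $P$. The theorem then follows with $\theta=\varepsilon/2$.

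So assume $D\mid n$, and apply Lemma 6 to the law $\mu$ of the flag. From now on, all entropies refer to $\nu$ and to base $q$.

Suppose that $X,Y$ are functions of the flag and that all conditional probabilities $\mu(X\mid Y)$ are at most $q^{-h}$. The chain rule for relative entropy gives
$$H(X\mid Y)\ge\mathbb E_\nu[-\log_q\mu(X\mid Y)]-\frac{\mathrm{KL}(\nu\|\mu)}{\ln q}\ge h-\varepsilon N.$$
The three hypotheses therefore yield, for $0\le k\le N$,
$$H(\ell_k)\ge tk-2\varepsilon N,\qquad H(x_k\mid\ell)\ge sk-2\varepsilon N,\qquad H(x\mid\ell)\ge\log_qW-\varepsilon N.\tag{6}$$

**Step 1: apply Mann's theorem.** Choose $a_0,b_0\in\{0,\dots,M\}$ minimizing $|S\cap[0,a)|-s'a$ and $|T\cap[0,b)|-\sigma b$, respectively. Put $j_0=mb_0$. Both minima are at most $0$, so (2) and (6) give
$$ma_0\le\frac{4\varepsilon N}{s-s'},\qquad H(\ell_{j_0})-H(u_{j_0}\mid P)\ge(t-\sigma)j_0-4\varepsilon N.\tag{7}$$
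By minimality, $|S\cap[a_0,a_0+k)|\ge s'k$ and $|T\cap[b_0,b_0+k)|\ge\sigma k$ for $0\le k\le M-a_0-b_0$. Set
$$U=\big(S+(T\cap[b_0,M))+\{0,1\}\big)\cap[0,M).$$
Lemma 3(b), applied to the nonnegative parts of $S-a_0$ and $T-b_0$, gives
$$|U|\ge\lambda(M-a_0-b_0).\tag{8}$$
This is trivially true if the right side is negative.

**Step 2: most positions in the blocks of $U$ contribute a full digit.** Call an integer $k$ *good* if $k=cm+\rho$ with $c\in U$ and $\varepsilon m\le\rho\le(1-\varepsilon)m-1$. Since $\varepsilon m\ge18$, there are at least $(1-3\varepsilon)m|U|$ good integers, and each satisfies $k+3\le N$.

Fix a good $k$. Choose $a\in S$ and $b\in T$ with $b\ge b_0$ and $c\in\{a+b,a+b+1\}$. The number of representations $k=i+j$ with $i\in\Lambda_a$ and $j\in\Lambda_b$ is $\rho+1$ if $c=a+b$, and $m-1-\rho$ otherwise. In both cases it is at least $\varepsilon m$.

Each representation has $j\ge j_0$, so $A_{k+2}\ge\alpha_{i,j+2}$ in the notation of Lemma 4. By (3), the averages of $d_i$ and $e_j$ over these representations are at most $\varepsilon$. Averaging Lemma 5 over them gives
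$$A_{k+2}\ge1-3\varepsilon-\frac K{\varepsilon m}\sum_{i+j=k}\Delta_{i,j}.$$
Sum over the good $k$. Since all $A_k$ are nonnegative, $m|U|\le N$ and $m\ge18K/\varepsilon^2$, we obtain
$$\sum_{k=j_0}^{N-1}A_k\ge(1-3\varepsilon)^2m|U|-\frac{18KN}{\varepsilon m}\ge m|U|-7\varepsilon N.\tag{9}$$

**Step 3: add up.** Substituting (6)–(9) into Lemma 4 gives
$$H(P)\ge\log_qW+(t-\sigma)j_0+\lambda(N-j_0)-\Big(12+\frac4{s-s'}\Big)\varepsilon N\ge\log_qW+\Big(\varphi-\frac{2\kappa}3\Big)N.$$
The point $P$ takes at least $q^{H(P)}$ values, and $q^N=p^n$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

### The lower bound

This is the standard discretization argument, and it needs no measurability assumption. For $X\subset\mathbb Z_p$ or $X\subset\mathbb Z_p^2$, let $\mathcal H^a_\infty(X)$ be the infimum of $\sum(\text{radius})^a$ over countable covers of $X$ by balls. This Hausdorff content is countably subadditive. We need the following discrete Frostman lemma.

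> **(F)** If $\mathcal H^a_\infty(X)\ge c>0$, then $X\bmod p^n$ carries a probability measure that gives each class modulo $p^k$ mass at most $p^{-ak}/c$, for $0\le k\le n$.

To prove (F), start with mass $1$. Repeatedly divide the mass of each class among its children, in proportion to the content of $X$ in each child. By subadditivity and induction, a class $Q$ modulo $p^k$ receives mass at most $\mathcal H^a_\infty(X\cap Q)/c\le p^{-ak}/c$.

Let $E$ be an $(s,t)$-Furstenberg set. Fix $0<s_1<s$, $0<t_1<t$, $d>\dim_HE$ and $\kappa>0$. After swapping the coordinates if necessary, we may assume that $\mathcal L$ consists of lines $y=ux+v$.

The map $(x,y)\mapsto(p^kx,p^{2k}y)$ preserves dimensions and acts on lines by $(u,v)\mapsto(p^ku,p^{2k}v)$. For each line of $\mathcal L$, every large $k$ moves its parameters into $\mathbb Z_p^2$ and gives the set
$$X_\ell=\{x\in\mathbb Z_p:(x,ux+v)\in E\}$$
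dimension greater than $s_1$. By countable stability of dimension, we may apply one such map and pass to a subfamily so that, for some $c>0$,
$$\mathcal L\subset\mathbb Z_p^2,\qquad\mathcal H^{t_1}_\infty(\mathcal L)>c,\qquad\mathcal H^{s_1}_\infty(X_\ell)>c\quad(\ell\in\mathcal L).$$

Take $n_0$ large, with $\sum_{n\ge n_0}n^{-2}<c$. Cover $E\cap\mathbb Z_p^2$ by balls of radius at most $p^{-n_0}$ with $\sum(\text{radius})^d\le1$. At most $p^{dn}$ of these balls have radius $p^{-n}$; let $E_n$ be their union. By subadditivity, each $\ell\in\mathcal L$ has some $n=n(\ell)\ge n_0$ with
$$\mathcal H^{s_1}_\infty\{x\in\mathbb Z_p:(x,ux+v)\in E_n\}\ge n^{-2}.\tag{10}$$
By subadditivity again, there is $n\ge n_0$ with $\mathcal H^{t_1}_\infty\{\ell:n(\ell)=n\}\ge n^{-2}$.

Use (F) to choose a random $\ell\bmod p^n$ from this subfamily. The set in (10) depends only on $\ell\bmod p^n$. Use (F) again to choose $x\bmod p^n$ from it. When $n_0$ is large, the resulting flag satisfies the hypotheses of Theorem 2 with exponents $s_1,t_1$ and $W=n^{-2}p^{s_1n}$. Its point lies in $E_n\bmod p^n$, so
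$$p^{dn}\ge n^{-2}p^{(s_1+\varphi(s_1,t_1)-\kappa)n}.$$
Letting $n_0\to\infty$ gives $d\ge s_1+\varphi(s_1,t_1)-\kappa$. Now let $d\to\dim_HE$, $s_1\to s$, $t_1\to t$ and $\kappa\to0$.

### Sharpness

We adapt the lattice example in [W]. For $\tau\in[0,1]$, let $C_\tau\subset\mathbb Z_p$ be the set of numbers whose base-$p$ digits vanish at all positions in $\bigcup_{k\ge1}[\tau k!,k!)$. Thus $C_0=\{0\}$, and every element of $C_\tau$ has residue less than $p^{\tau k!+1}$ modulo $p^{k!}$.

Suppose $\tau>0$ and $k!\le n<(k+1)!$. The positions in $[(k-1)!,\tau k!)$ and in $[k!,\tau(k+1)!)$ are unrestricted. So the number of unrestricted positions below $n$ is at least $\tau n-(k-1)!$ if $n\le\tau(k+1)!$, and at least $\tau n-k!$ otherwise. In both cases it is at least $\tau n-o(n)$. Choose the unrestricted digits independently and uniformly. The mass distribution principle then gives
$$\dim_HC_\tau\ge\tau,\qquad\dim_H(C_\sigma\times C_\tau)\ge\sigma+\tau\qquad(\sigma,\tau\in[0,1]).$$

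Take $\tau=\varphi(s,t)$ and $\sigma=t-\tau\in[0,1]$. Then
$$E=\{(x,ux+v):x\in C_s,\ u\in C_\sigma,\ v\in C_\tau\}$$
is an $(s,t)$-Furstenberg set. By the definition of $\varphi$, we have $\sigma=0$, or $s+\sigma=\tau$, or $\tau=1$. In each case $ux+v$ takes $O(p^{\tau k!})$ values modulo $p^{k!}$. Hence, for every $k$, the set $E$ is covered by $O(p^{(s+\tau)k!})$ balls of radius $p^{-k!}$. Therefore $\dim_HE\le s+\varphi(s,t)$. ∎
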